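\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\dz}{{\det}_\zeta}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{$P(\phi)_2$ Quantum Field Theories Extend to Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

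\begin{document}
\maketitle

\begin{abstract}
We show that every $P(\phi)_2$ theory is a fully extended field theory of
the kind proposed by Segal and by Stolz and Teichner. Points give von Neumann
algebras, intervals give bimodules which compose by Connes fusion, and
Riemannian surfaces with cusps give bounded bimodule maps.
\end{abstract}

\section{Introduction}

A mass $m>0$ and a real polynomial $P$, bounded below, are given once and for
all. On a closed Riemannian surface $M$, the path integral with action
\[
\int_M\Big(\tfrac12(|d\phi|^2+m^2\phi^2)+P(\phi)\Big)dA
\]
has a rigorous meaning as the Feynman--Kac measure
\begin{equation}\label{FK}
\dz(\Delta+m^2)^{-1/2}\,e^{-V_M}\,d\gamma_M .
\end{equation}
Here $\gamma_M$ is the free field of mass $m$, and $V_M$ is the integral of
$P(\phi)$, normal ordered with respect to the local kernel
$C_0=-\frac1{2\pi}\log(m\,d(x,y))$.

Pickrell \cite[Theorem 2]{Pi} showed that these measures satisfy Segal's sewing
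axioms, and Lin \cite{Lin} gave a second proof, with applications. In both
theorems a surface is cut along closed geodesics. Following Segal \cite{S},
Pickrell singled out two ways in which this falls short of locality
\cite[Remark 2(b)]{Pi}. First, closed geodesics are scarce, so a surface need
not be divisible at all. Second, the Hilbert space of a circle ought to be
assembled from data attached to intervals.

We remove both shortcomings, for every $P$ and $m$. To a point we attach a von
Neumann algebra and to an interval a bimodule, so that joining intervals
corresponds to Connes fusion. In particular the Hilbert space of a circle is the
fusion of the bimodules of two arcs. To a surface lying between two smooth
curves we attach a bounded bimodule map. The curves need not be geodesic or
closed, and they may touch or overlap. The maps compose exactly, with no
projective factor, in both the time and the space direction. Every surface can
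then be built from arbitrarily small pieces, and for surfaces with geodesic
boundary we recover the operators of \cite{Pi}. The precise statement is
Theorem~\ref{main}. As far as we know it is new even for $P=0$.

The paper is arranged as follows.

Section~\ref{prelim} fixes notation and states the extended axioms. Axioms of
this type were proposed by Stolz and Teichner \cite{ST}. Ours are the Riemannian
version of those of Henriques \cite{H}, who gave a partial construction of
rational conformal examples.

Section~\ref{hilbert}, with Appendix A, constructs the algebras and bimodules.
They do not depend on $P$, as the locally Fock property of Glimm and Jaffe would
suggest. The device of attaching collars to an interval comes from \cite{ST,H},
and Proposition~\ref{fusion} is an analogue of the fusion of vacuum sectors of a
conformal net \cite{BDH2}. We prove it by showing that the measure class of the
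time zero field has a Markov property, although the measure itself has none.

In Section~\ref{fkm} we show that the conditional expectation of $e^{-V}$ in a
domain is bounded uniformly in the boundary field, even if the domain has cusps.

Section~\ref{sewing} contains the theorem and its proof. It ends by showing that
half-densities cannot be sewn along a curve with a corner, which is why cusps
are used. As in \cite{Pi}, the gluing formula of \cite{BFK} is essential. We
write amplitudes as conditional expectations, as in \cite{Pi,Lin,GKRV}. Sewing
along closed hypersurfaces is also known for Liouville theory \cite{GKRV}, for
$\phi^4_3$ on cylinders \cite{BG}, and in perturbation theory \cite{KMW}. In
\cite{GRW} Liouville amplitudes are sewn along arcs which end on a physical
boundary, whereas our arcs end in the bulk. Bounded operators for surfaces with
overlapping boundaries have been constructed in chiral conformal field theory by
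Tener \cite{T} and by Henriques and Tener \cite{HT}.

\section{Preliminaries}\label{prelim}

Fields are real, state spaces are complex, and surfaces are oriented. The
letters $A,c,\delta$ denote positive constants which may change from line to
line.

Let $W$ be a real separable Hilbert space of distributions. A \emph{positive
form} is a quadratic form $Q$ on $W$ whose square root is an equivalent norm. We
identify continuous forms with symmetric operators $W\to W^*$, and call a form
$q$ compact, Hilbert--Schmidt or trace class if $Q^{-1}q$ is. Let $\mu_Q$ be the
centered Gaussian measure with Cameron--Martin space $(W,Q)$. Each $f\in W^*$
defines a random variable $\phi(f)$ of variance $(f,Q^{-1}f)$. We use the
following standard facts \cite{B}.

\begin{itemize}
\item[(G1)] $\mu_Q$ and $\mu_{Q'}$ are equivalent if $Q'-Q$ (equivalently, the
difference of the covariances) is Hilbert--Schmidt. Otherwise they are mutually
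singular.
\item[(G2)] A trace class form $q$ defines a random variable $q(\phi)$, which is
linear in $q$ and depends only on the measure class. If $Q+q$ is a positive
form, then $e^{-q/2}\mu_Q=\det(1+Q^{-1}q)^{-1/2}\mu_{Q+q}$, and $e^{-q/2}\in
L^p(\mu_Q)$ for some $p>1$.
\item[(G3)] A continuous surjection $\pi:W\to W'$ extends measurably. It carries
$\mu_Q$ to the Gaussian with covariance $\pi Q^{-1}\pi^*$, whose form is
$w'\mapsto\min\{Q(w):\pi w=w'\}$. A $Q$-orthogonal splitting of $W$ gives
independent summands.
\item[(G4)] The translate of $\mu_Q$ by $w\in W$ has density
$\exp(Q(\phi,w)-\frac12Q(w))$. A function which is a.e.\ invariant under each
translation in a subspace $W_0\subset W$ is measurable with respect to the
$\phi(f)$ with $f|_{W_0}=0$.
\end{itemize}

On a complete Riemannian $1$-manifold $Y$ without boundary put
$\omega=(\Delta_Y+m^2)^{1/2}$. This is a positive form on the Sobolev space
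$W^{1/2}(Y)$.

Let $N$ be a compact Riemannian surface with smooth boundary $Y$. Put
$\cE_N(u)=\int_N(|du|^2+m^2u^2)dA$ for $u\in W^1(N)$, and let $L_N$ be
$\Delta+m^2$ with Dirichlet conditions. Let $\Pi_N\eta$ be the solution of
$(\Delta+m^2)u=0$ with boundary value $\eta$. The Dirichlet to Neumann operator
is the positive form $D_N(\eta)=\cE_N(\Pi_N\eta)$ on $W^{1/2}(Y)$. Its massless
analogue $D_N^0$ differs from $\Delta_Y^{1/2}$ by a smoothing operator, whatever
the curvature of $Y$ (see \cite{GPPS}), and $D_N-D_N^0=m^2(\Pi_N^0)^*\Pi_N$ has
order $-1$. Thus $D_N-\omega$ has order $-1$, and $D_N$ belongs to
\[
\cQ(Y)=\{\text{positive forms $Q$ on $W^{1/2}(Y)$ with $Q-\omega$ trace class}\}.
\]
For $Q,Q'\in\cQ(Y)$ put
$\Det(Q+Q')=\dz(2\omega)\det\big((2\omega)^{-1}(Q+Q')\big)$. For a sum of two
Dirichlet to Neumann operators this is the zeta determinant \cite{KV}. If a
smooth closed surface $M$ is cut by a smooth closed $1$-manifold into $N$ and
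$N'$, then
\begin{equation}\label{BFK}
\dz L_M=\dz L_N\,\dz L_{N'}\,\Det(D_N+D_{N'}).
\end{equation}
This is the formula of Burghelea, Friedlander and Kappeler, whose local constant
equals $1$ in dimension two \cite{BFK,Lee}.

\subsection{Segal's definition (the extended version)}

As in \cite{KS}, we equip manifolds with germs of surfaces, so that sewing
produces smooth metrics. A \emph{slice} is a Riemannian surface $O$ without
boundary, together with a closed subset $N$, the past, which is a surface with
smooth boundary $Y$. The bordism bicategory is the following.

An \emph{object} $B$ is the germ of a slice along a finite subset of $Y$, with a
direction along $Y$ chosen at each point.

A \emph{$1$-morphism} $I:B_0\to B_1$ is the germ of a slice along a finite
disjoint union $I\subset Y$ of circles and compact arcs. The germs at the ends
are identified with $B_0\sqcup B_1$, the directions pointing inward at $B_0$ and
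outward at $B_1$. An arc running from $B_0$ to $B_1$ may have length zero; this
provides identities and isomorphisms of objects. The composite of $I:B_0\to B_1$
and $J:B_1\to B_2$ is written $I\cup J$.

A \emph{$2$-morphism} $\Sigma:I_0\Rightarrow I_1$ is given by two nested slices
$N_0\subset N_1\subset O$, with $I_i$ realized in $Y_i=\partial N_i$. We require
that
\[
\supp\Sigma=\overline{N_1\setminus N_0}
\]
be compact and meet $Y_i$ only in the interior of $I_i$. Outside the support
$I_0$ and $I_1$ must coincide, together with the labels of their ends. We keep
only the germ along $\supp\Sigma\cup I_0\cup I_1$, up to isometry. An isometry
of $1$-morphisms is a $2$-morphism with empty support.

Vertical composition $\Sigma_2\circ\Sigma_1$ sews along a $1$-morphism, and
horizontal composition $\Sigma\cup\Sigma'$ sews along an object. Exchanging past
and future, and reversing the orientation of $O$, gives $\Sigma^*:I_1^*\Rightarrow
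I_0^*$. A $2$-morphism between closed $1$-manifolds $Y_0,Y_1$ will be called a
\emph{cobordism}. It is \emph{thick} if $Y_0\cap Y_1=\emptyset$.

We recall Connes fusion from \cite[Section 3]{BDH1}. Let $\cM_1$ be a right and
$\cM_2$ a left module over a von Neumann algebra $\cA$ with standard form
$L^2\cA$. Then $\cM_1\boxtimes_\cA\cM_2$ is the Hilbert space generated by
symbols $x\otimes\xi\otimes y$, where $\xi\in L^2\cA$ and $x:L^2\cA\to\cM_1$,
$y:L^2\cA\to\cM_2$ are bounded module maps, with
\[
\langle x\otimes\xi\otimes y,\;x'\otimes\xi'\otimes y'\rangle
=\langle\xi,(y^*y')(x^*x')\xi'\rangle .
\]
The same vector is written $x\boxtimes y\xi$ or $x\xi\boxtimes y$.

\begin{definition}\label{ext}
An \emph{extended unitary field theory} assigns a von Neumann algebra $\cA(B)$
to each object, a separable Hilbert $\cA(B_0)$-$\cA(B_1)$-bimodule $\cM(I)$ to
each $1$-morphism, a bounded bimodule map $\cZ(\Sigma)$ to each $2$-morphism,
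and a unitary bimodule map
\[
\Phi_{I,J}:\cM(I)\boxtimes_{\cA(B_1)}\cM(J)\to\cM(I\cup J)
\]
to each composable pair, subject to the following conditions.
\begin{enumerate}
\item Isomorphisms of objects induce isomorphisms of algebras. They are sent to
the corresponding bimodules $L^2\cA(B)$, for which $\Phi$ is the canonical map.
The maps $\Phi$ are associative.
\item $\cZ$ preserves identities, and
$\cZ(\Sigma_2\circ\Sigma_1)=\cZ(\Sigma_2)\cZ(\Sigma_1)$.
\item $\cZ(\Sigma\cup\Sigma')\,\Phi=\Phi\,(\cZ(\Sigma)\boxtimes\cZ(\Sigma'))$.
\item $\cM(I^*)=\cM(I)$ and $\cZ(\Sigma^*)=\cZ(\Sigma)^*$.
\item $\cA$, $\cM$, $\cZ$ and $\Phi$ take disjoint unions to tensor products,
compatibly with regrouping and permuting the factors.
\end{enumerate}
\end{definition}

\begin{remark}
These conditions spell out a symmetric monoidal functor to the bicategory of von
Neumann algebras. As in \cite{Pi}, the definition says nothing about continuity
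in families of surfaces, and we do not discuss that question.
\end{remark}

\section{The Hilbert Spaces, Algebras and Bimodules}\label{hilbert}

By a \emph{piece} we mean a complete Riemannian $1$-manifold with finitely many
components, possibly with boundary. Embed a piece $X$ as a closed subset of a
piece $Y$ without boundary. Let $\cC(X)$ be the measure class on $\cD'(X^\circ)$
obtained from $\mu_{2\omega}$ by restricting fields to the interior $X^\circ$.
(The factor $2$ affects the class. It is needed because a curve in a surface has
two sides; compare \cite{Lin}.) Let $\fh(X)$ be the closure of
$C_c^\infty(X^\circ)$ for the inner product $(f,(2\omega)^{-1}f')$.

\begin{lemma}\label{markov}
(a) $\cC(X)$ does not depend on $Y$.

(b) Suppose that $X=X_1\cup X_2$, where $X_1$, $X_2$ and $C=X_1\cap X_2$ are
pieces, and that $X\setminus X_1$ and $X\setminus X_2$ have disjoint closures.
Then $\cC(X)$ contains a measure for which $\phi|_{X_1}$ and $\phi|_{X_2}$ are
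conditionally independent given $\phi|_C$.
\end{lemma}

\begin{proof}
(a) We compare $Y$ with the piece $Y'$ obtained by attaching a half-line to each
boundary point of $X$. A neighborhood of $X$ is common to $Y$ and $Y'$.
Multiplication by a cutoff supported there and equal to $1$ on $X$ is bounded
between $W^{1/2}(Y)$ and $W^{1/2}(Y')$ in both directions, by interpolation. By
duality the two covariances define equivalent norms on $C_c^\infty(X^\circ)$.

On $\R$ the kernel of $(2\omega)^{-1}$ is smooth off the diagonal and decays
exponentially with all derivatives. On a circle it is the periodization of this
kernel. So the difference of the two covariance kernels on $X\times X$ extends
to a Schwartz function on $Y'\times Y'$. It is therefore Hilbert--Schmidt on
$W^{-1/2}(Y')$, and (G1) applies.

(b) Choose $\chi\in C^\infty(Y)$ with compactly supported derivative, equal to
$1$ near the closure of $X\setminus X_2$ and to $0$ near the closure of
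$X\setminus X_1$. Multiplication by $\chi$ is bounded on $\fh(Y)$. Looking at
supports of test functions gives
\[
\fh(X)=\fh(X_1)+\fh(X_2),\qquad (1-\chi)\fh(X_1)\subset\fh(C),\qquad
\chi\fh(X_2)\subset\fh(C).
\]
Let $\chi^*$ be the adjoint of $\chi$ in $\fh(Y)$. Then $\chi-\chi^*$ is
unitarily equivalent to $\omega^{-1/2}[\chi,\omega]\omega^{-1/2}$ on $L^2(Y)$. On
each component the Fourier kernel of this operator is bounded by a multiple of
$|\widehat{\chi'}(p-q)|\,(\omega(p)\omega(q))^{-1/2}$. This is square
integrable, because $\int\omega(p)^{-1}\omega(p+k)^{-1}dp\le\int\omega(p)^{-2}dp$
(with sums in place of integrals on a circle). So $\chi-\chi^*$ is
Hilbert--Schmidt.

Put $E_i=\fh(X_i)\ominus\fh(C)$. For $e_i\in E_i$ we have $\langle
(1-\chi)e_1,e_2\rangle=0=\langle e_1,\chi e_2\rangle$, and hence
\[
\langle e_1,e_2\rangle=\langle(\chi-\chi^*)e_1,e_2\rangle .
\]
Thus the product of the projections onto $E_1$ and $E_2$ is Hilbert--Schmidt. If
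$e\in E_1\cap E_2$, then $e=(1-\chi)e+\chi e\in\fh(C)$, so $e=0$. By compactness
the product of the projections has norm less than $1$. It follows that the inner
product on $\fh(X)=\fh(C)+E_1+E_2$ which declares the three summands orthogonal
is equivalent to the given one, with Hilbert--Schmidt difference. By (G1) the
Gaussian measure with this covariance lies in $\cC(X)$, and it has the required
property.
\end{proof}

Let $\cH(X)$ be the space of half-densities of $\cC(X)$; see Appendix A. For
closed $X$ this is the state space of \cite{Pi,Lin}, and $\cH(\R)$ is Fock
space. Taking $C=\emptyset$ in the lemma gives $\cH(X_1\sqcup
X_2)=\cH(X_1)\otimes\cH(X_2)$. The \emph{Weyl operators} in an open set
$U\subset X^\circ$ are the unitaries on $\cH(X)$ given by multiplication by
$e^{i\phi(f)}$ and by the translation $\tau_g$ of fields, for $f,g\in
C_c^\infty(U)$.

\subsection{Local operators}

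Let $X$ and $X'$ be pieces with the same boundary. A thin closed collar $C$ of
the boundary can be regarded as lying in both.

\begin{definition}
A bounded operator $t:\cH(X)\to\cH(X')$ is \emph{local} if, for some collar $C$,
it intertwines multiplication by bounded functions of $\phi|_C$. The space of
local operators is denoted by $\cL(X,X')$.
\end{definition}

A local operator is a measurable family $t(\eta)$ of operators between the
half-densities of the conditional classes given $\phi|_C=\eta$. Attach a piece
$K$ along some of the boundary points, and apply Lemma~\ref{markov}(b) to $X$
and $C\cup K$. It shows that the conditional class on $X\cup K$, given
$\phi|_{C\cup K}$, is the conditional class on $X$ given $\phi|_C$. So the same
family $t(\phi|_C)$ defines an operator
\[
t_K:\cH(X\cup K)\to\cH(X'\cup K),
\]
the \emph{extension} of $t$. If $K$ is attached along the empty set, then
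$t_K=t\otimes1$.

\begin{lemma}\label{local}
(a) The map $t\mapsto t_K$ is independent of the collar. It is isometric and
preserves products and adjoints. Moreover $t_K$ is local, and
$(t_K)_{K'}=t_{K\cup K'}$.

(b) If $s\in\cL(X,X')$ and $t\in\cL(K,K')$, then $s_{K'}t_X=t_{X'}s_K$.

(c) If $\partial X\ne\emptyset$, then $\cL(X,X')$ contains a unitary.

(d) $t_K$ intertwines the Weyl operators in $K^\circ$. Conversely, suppose that
$X\cup K$ is closed and that a bounded operator $T:\cH(X\cup K)\to\cH(X'\cup K)$
intertwines the Weyl operators in $(C\cup K)^\circ$. Then $T=t_K$ for a unique
$t\in\cL(X,X')$.
\end{lemma}

\begin{proof}
(a) Norms, products and adjoints are computed fiber by fiber, and the class of
$\phi|_C$ does not depend on $K$. A thin collar $\tilde C$ of $X\cup K$ lies in
$C\cup K$, so $t_K$ is local. Its fiber over a value of $\phi|_{\tilde C}$ is
the direct integral of $t(\phi|_C)$ over the conditional class of $\phi|_{C\cup
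K}$. Disintegration in stages now gives $(t_K)_{K'}=t_{K\cup K'}$. The case
$K=\emptyset$ is independence of the collar.

(b) Let $C$ and $C'$ be collars for $s$ and $t$, and condition on $\phi|_{C\cup
C'}$. Apply Lemma~\ref{markov}(b) first to $X\cup C'$ and $C\cup K$, and then
within each of these. The conditional class on $X\cup K$ is seen to be the
product of the class on $X$ given $\phi|_C$ and the class on $K$ given
$\phi|_{C'}$. Both sides of the identity have fibers $s(\phi|_C)\otimes
t(\phi|_{C'})$.

(c) An orthonormal basis of $\fh(X)\ominus\fh(C)$ gives a sequence of
independent standard Gaussians, independent of $\phi|_C$. It identifies $\cH(X)$
with $\cH(C)\otimes\mathcal F$, where $\mathcal F$ is the $L^2$ space of such a
sequence. The same holds for $X'$.

(d) The Weyl operators in $K^\circ$ act only on the factor $\cH(C\cup K)$ of
$\cH(X\cup K)=\cH(C\cup K)\otimes\mathcal F$, and they commute with functions of
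$\phi|_C$. This gives the first statement.

Conversely, the multiplication operators $e^{i\phi(f)}$ generate all bounded
functions of $\phi|_{C\cup K}$. Hence $T$ is a function of $\phi|_{C\cup K}$
with values in operators on $\mathcal F$. This function is a.e.\ invariant under
each translation in $C_c^\infty(K^\circ)$. By (G4) it depends only on the
$\phi(f)$ with $f\in W^{-1/2}$ supported in $C$. Such $f$ are limits of elements
of $C_c^\infty(C^\circ)$ (contract each interval slightly and mollify). So $T$
is a function of $\phi|_C$.
\end{proof}

\subsection{Points and intervals}

Let $\mathcal R$ be the von Neumann algebra on $\cH(\R)$ generated by the Weyl
operators in $(-\infty,0)$. This is the wedge algebra of the free field. Its
commutant is generated by the Weyl operators in $(0,\infty)$, and the vacuum is
cyclic and separating \cite{Ar,BW}. Hence $L^2\mathcal R=\cH(\R)$. For an object
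$B$ put $B_-=B\times(-\infty,0]$, $B_+=B\times[0,\infty)$, and
\[
\cA(B)=\mathcal R^{\bar\otimes B},\qquad\text{so that}\qquad
L^2\cA(B)=\cH(B_-\cup B_+).
\]
The left and right actions are generated by the Weyl operators in $B_-^\circ$
and $B_+^\circ$. For $I:B_0\to B_1$ put
\[
\tilde I=(B_0)_-\cup I\cup(B_1)_+,\qquad \cM(I)=\cH(\tilde I).
\]
Write $\tilde I=X\cup(B_1)_+$. If $B_1\neq\emptyset$, choose a unitary
$s\in\cL((B_1)_-,X)$. Its extension $L^2\cA(B_1)\to\cM(I)$ is a unitary which
intertwines the Weyl operators in $(B_1)_+^\circ$. So these operators generate a
normal right action of $\cA(B_1)$ on $\cM(I)$, independent of $s$. The left
action of $\cA(B_0)$ is obtained in the same way, and the two actions commute.

\begin{proposition}\label{fusion}
Let $I$ end and $J$ begin at $B$, and write $\tilde I=X\cup B_+$, $\tilde
J=B_-\cup K$. There is a unique unitary bimodule map
$\Phi_{I,J}:\cM(I)\boxtimes_{\cA(B)}\cM(J)\to\cH(X\cup K)=\cM(I\cup J)$ such
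that
\begin{equation}\label{Phi}
\Phi(s_{B_+}\boxtimes\zeta)=s_K\zeta,\qquad
\Phi(\zeta'\boxtimes t_{B_-})=t_X\zeta'
\end{equation}
for all $s\in\cL(B_-,X)$, $t\in\cL(B_+,K)$, $\zeta\in\cM(J)$, $\zeta'\in\cM(I)$.
These maps satisfy conditions 1 and 5 of Definition~\ref{ext}.
\end{proposition}

\begin{proof}
By Lemma~\ref{local}(d), $s_{B_+}$ and $t_{B_-}$ are module maps from
$L^2\cA(B)$. Set
\[
\Phi(s_{B_+}\otimes\xi\otimes t_{B_-})=s_Kt_{B_-}\xi=t_Xs_{B_+}\xi .
\]
This preserves inner products, since Lemma~\ref{local}(a),(b) give
\[
(s_Kt_{B_-})^*s'_Kt'_{B_-}=t_{B_-}^*(s^*s')_Kt'_{B_-}
=(t^*t')_{B_-}(s^*s')_{B_+}.
\]
If $B=\emptyset$, then $\Phi$ is the identification
$\cH(X)\otimes\cH(K)=\cH(X\sqcup K)$. Otherwise take $s$ and $t$ unitary. Every
generator $x\otimes\xi\otimes y$ equals
$s_{B_+}\otimes(s_{B_+}^*x)(t_{B_-}^*y)\xi\otimes t_{B_-}$, and $s_Kt_{B_-}$ is
unitary. So $\Phi$ is everywhere defined and onto, and it satisfies \eqref{Phi}.
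The two formulas in \eqref{Phi}, with Lemma~\ref{local}(d), show that it
intertwines the right and the left actions respectively.

If $I$ has length zero, then $X=B_-$, and taking $s=1$ shows that $\Phi$ is the
canonical map. The same applies to $J$. In a triple fusion the vectors
$s\boxtimes\zeta\boxtimes t$ are total, where $\zeta$ lies in the middle
bimodule and $s,t$ are local operators for the two outer intervals. The two ways
of applying $\Phi$ apply the extensions of $s$ and $t$ to $\zeta$ in the two
possible orders. They agree by Lemma~\ref{local}(a),(b). Finally, a tensor
product of local operators is local, and extension commutes with tensor
products. So \eqref{Phi} is compatible with disjoint unions.
\end{proof}

In particular, if a circle is the union of two arcs $I$ and $J$, then
$\cH(S^1)\cong\cM(I)\boxtimes_{\mathcal R\bar\otimes\mathcal R}\cM(J)$.

\section{Feynman--Kac Measures}\label{fkm}

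Let $M$ be a closed surface. The free field is $\gamma_M=\mu_{\cE_M}$, with
covariance $G_M=L_M^{-1}$ and expectation $\E_M$.

\subsection{Normal ordering}

For $b\in\R$ put $P_b=\exp(\frac b2\frac{d^2}{dz^2})P$. Let $\delta_{r,x}$ be a
standard mollifier supported within distance $r$ of $x$, and put
$v_r(x)=(\delta_{r,x},C_0\delta_{r,x})$. For a Borel set $E\subset M$ the limit
\begin{equation}\label{V}
V_E=\lim_{r\downarrow0}\int_EP_{-v_r(x)}\big(\phi(\delta_{r,x})\big)\,dA(x)
\end{equation}
exists in $L^2(\gamma_M)$. It is additive in $E$, and it tends to $0$ in $L^2$
with the area of $E$. It is also local: for open $U$, the variable $V_U$ is a
function of $\phi|_U$ which depends only on the metric of $U$. See
\cite{GJ,Pi,Lin}.

\subsection{A bound uniform in the boundary field}

For open $U\subset M$, the splitting $W^1(M)=W^1_0(U)\oplus W^1_0(U)^\perp$
writes the free field as a sum $\phi=\psi+h$ of independent terms. Here $\psi$
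has the Dirichlet covariance $G=L_U^{-1}$. The field $h$ is smooth in $U$, and
it determines $\phi(f)$ for every $f\in W^{-1}(M)$ supported outside $U$. Put
$d(x)=\min(1,d(x,M\setminus U))$ and $n=\deg P$.

\begin{theorem}\label{nelson}
Suppose that $\int_U|\log d|^{n/2}dA<\infty$. Then $\E_M[e^{-V_U}\mid h]$ is
essentially bounded.
\end{theorem}

The hypothesis holds whenever $\partial U$ lies in finitely many smooth compact
curves. The proof is Nelson's argument \cite[Section 8.6]{GJ}, with a cutoff
adapted to the size of $h$.

\begin{proof}
We may assume $n\ge2$. Let $a>0$ be the leading coefficient of $P$. By Young's
inequality,
\begin{equation}\label{young}
P_b(z)\ge\tfrac a2z^n-A(1+|b|)^{n/2},\qquad
|P_b^{(k)}(z)|\le A(1+|z|+|b|^{1/2})^{n-k}.
\end{equation}
Let $b(x)$ be the value of $G-C_0$ on the diagonal. The maximum principle gives
$0\le(G_M-G)(x,x)\le\sup_{y\notin U}G_M(x,y)$. Hence $|b|\le A(1+|\log d|)$, and
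$b\in L^{n/2}(U)$.

By Fatou's lemma it suffices to bound $\E[e^{-V_E}\mid h]$ for compact $E\subset
U$. Fix $E$ and $h$, and put $H=\|h\|_{L^n(E)}$. All constants below are
independent of $E$ and $h$. Expanding \eqref{V} in Wick powers of $\psi$ gives
\[
V:=V_E=\sum_{k=0}^n\int f_k\,{:}\psi^k{:}\,dA,\qquad
f_k(x)=\frac{1_E(x)}{k!}P_{b(x)}^{(k)}(h(x)).
\]
By \eqref{young}, $\|f_k\|_{n/(n-1)}\le A(1+H)^{n-1}$ for $k\ge1$.

Let $p_t$ be the Dirichlet heat kernel of $U$, and put
$G_\epsilon=\int_\epsilon^\infty e^{-m^2t}p_t\,dt$. Since $p_t$ is dominated by
the heat kernel of $M$, we have $0\le p_t\le A(1+1/t)$ and $\int
p_t(x,y)\,dA(y)\le1$. For $\epsilon=e^{-\lambda}$ with $\lambda\ge1$, and $1\le
q<\infty$, it follows that
\[
0\le G_\epsilon\le G,\qquad G_\epsilon(x,x)\le A\lambda,\qquad
\|G\|_{L^q(U^2)}\le A_q,\qquad
\|G-G_{2\epsilon}\|_{L^q(U^2)}\le A_q\epsilon^{1/q}.
\]
Let $V^\epsilon$ be obtained from $V$ by using the Wick powers of
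$\psi_\epsilon=e^{-\epsilon L_U}\psi$. By \eqref{young},
\begin{equation}\label{lower}
V^\epsilon=\int_EP_{b(x)-G_{2\epsilon}(x,x)}(h+\psi_\epsilon)\,dA
\ge\tfrac a2\|h+\psi_\epsilon\|_{L^n(E)}^n-A_1\lambda^{n/2}.
\end{equation}
Moreover
\[
\E(V-V^\epsilon)^2=\sum_{k\ge1}k!\iint f_k(x)f_k(y)\,
(G^k-2G_\epsilon^k+G_{2\epsilon}^k)(x,y).
\]
The kernel here is at most $kG^{k-1}(G-G_{2\epsilon})$ in absolute value, so its
$L^n(U^2)$ norm is $O(\epsilon^\delta)$. H\"older's inequality gives
\begin{equation}\label{error}
\|V-V^\epsilon\|_2\le A(1+H)^{n-1}e^{-\delta\lambda}.
\end{equation}

A Gaussian polynomial $X$ of degree at most $n$ satisfies
\begin{equation}\label{tail}
\Pr(|X|>s)\le A\exp\big(-c\,(s/\|X\|_2)^{2/n}\big),
\end{equation}
with constants depending only on $n$ \cite[Theorem 6.7]{J}. We use this to
estimate $\Pr(V<-t)$ for large $t$.

If $H\le t$, choose $\lambda$ with $A_1\lambda^{n/2}=t-1$. Then
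$V^\epsilon\ge1-t$ by \eqref{lower}, and $\|V-V^\epsilon\|_2\le t^{-n}$ by
\eqref{error}. So $\Pr(V<-t)\le\Pr(|V-V^\epsilon|>1)\le Ae^{-ct^2}$.

If $H>t$, choose $\lambda=H^{1/2}$. Again $\|V-V^\epsilon\|_2\le t^{-n}$. By
\eqref{lower}, $V^\epsilon\ge0$ unless $\|\psi_\epsilon\|_{L^n(E)}>H/2$. The
polynomial $\int_E\psi_\epsilon^n\,dA$ has $L^2$ norm at most $A\lambda^{n/2}$.
So by \eqref{tail} the exceptional event has probability at most
$Ae^{-cH^2/\lambda}\le Ae^{-ct^{3/2}}$.

In both cases $\Pr(V<-t)\le Ae^{-ct^{3/2}}$, and this bounds $\E e^{-V}$.
\end{proof}

Applying the theorem to multiples of $P$ shows that $e^{-V_U}$ lies in every
$L^p(\gamma_M)$ with $p<\infty$.

\section{Surfaces, Operators, and Sewing}\label{sewing}

For a closed $1$-manifold $Y$ and $Q\in\cQ(Y)$, define the positive half-density
\[
\Omega_Q=\dz(2\omega)^{-1/4}\,e^{-\frac12(Q-\omega)(\eta)}\,
\mu_{2\omega}^{1/2}\in\cH(Y).
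\]
By (G2),
\begin{equation}\label{product}
\Omega_Q\Omega_{Q'}=\Det(Q+Q')^{-1/2}\mu_{Q+Q'} .
\end{equation}

Let $N$ be a compact surface with boundary $Y$. For $Q\in\cQ(Y)$, consider the
Gaussian field on $N$ whose form is $\cE_N(u)+Q(u|_Y)$. It is the sum of a
Dirichlet free field and an independent term $\Pi_N\eta$, where the boundary
value $\eta$ has law $\mu_{D_N+Q}$. Changing $Q$ multiplies the measure by a
function of $\eta$ which lies in $L^p$ for some $p>1$. So the algebra $\cO(N)$
of random variables with all moments finite does not depend on $Q$, and neither
does $\E[F\mid\eta]$. If $N$ lies in a closed surface $M$, the law of $\phi|_N$
under $\gamma_M$ is one of these measures. Hence $e^{-V_N}\in\cO(N)$, and
$\cO(N)\subset\cO(N_1)$ when $N\subset N_1$.

\begin{definition}
For $F\in\cO(N)$ put
\[
[N,F]=\dz(L_N)^{-1/2}\,\E[F\mid\eta]\;\Omega_{D_N}\in\cH(Y).
\]
\end{definition}

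For fixed $N$ these vectors are dense, even if $F$ is restricted to bounded
functions of $\eta$.

Let $\Sigma:Y_0\Rightarrow Y_1$ be a cobordism. A \emph{cap} is a compact
surface $N$ with boundary $Y_0$ which agrees near $Y_0$ with the past side of
the germ. A \emph{cocap} $N'$ is defined in the same way, using the future side
of $Y_1$. Both exist, since a collar can be closed off with discs. Sewing gives
smooth surfaces $\Sigma N$ and $N'\Sigma$, with boundaries $Y_1$ and $Y_0$, and
a closed surface $N'\Sigma N$. We write $V_\Sigma$ for the interaction in the
open region between $Y_0$ and $Y_1$.

\begin{theorem}\label{main}
(a) The algebras, bimodules and unitaries of Section~\ref{hilbert} are part of
an extended unitary field theory $\cZ$ such that
\begin{equation}\label{defZ}
\cZ(\Sigma)[N,F]=[\Sigma N,Fe^{-V_\Sigma}]
\end{equation}
for every cobordism $\Sigma$, every cap $N$ and every $F\in\cO(N)$. In
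particular the value of $\cZ$ on a closed surface is the total mass of
\eqref{FK}.

(b) If $\Sigma$ is a thick cobordism, then $\cZ(\Sigma)$ is trace class, with
kernel $[\Sigma,e^{-V_\Sigma}]\in\cH(Y_0)\otimes\cH(Y_1)$. If $Y_0=Y_1$ as
$1$-morphisms, its trace is the value of $\cZ$ on the closed surface obtained by
sewing $Y_1$ to $Y_0$.

(c) Given a $2$-morphism and an open cover of its support, the $2$-morphism is a
finite vertical composite of $2$-morphisms, each supported in one member of the
cover.
\end{theorem}

The proof has five parts. The first sews vectors along smooth closed curves. The
second shows that \eqref{defZ} defines a bounded operator. The third shows that
this operator does not involve the field or the ambient metric where $Y_0$ and
$Y_1$ coincide. The fourth uses this to pass from closed curves to intervals,
and the fifth proves (b) and (c).

\subsection{Part 1. Sewing along smooth closed curves}

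Let $N$ and $N'$ have the same Riemannian boundary $Y$, and let $M=N\cup_YN'$.
The metric of $M$ may be only Lipschitz along $Y$. In any case the form
$\cE_M=\cE_N+\cE_{N'}$ on $W^1(M)$ defines a free field $\gamma_M$. Put
\[
z(N,N')=\big(\dz L_N\,\dz L_{N'}\,\Det(D_N+D_{N'})\big)^{-1/2}.
\]
If $M$ is smooth, this is $\dz(L_M)^{-1/2}$ by \eqref{BFK}. We write
$(\cdot,\cdot)$ for the bilinear pairing of half-densities.

\begin{lemma}\label{sew}
The measure $[N,F]\,[N',F']$ is the image of $z(N,N')FF'\gamma_M$ under
$\phi\mapsto\phi|_Y$. In particular $([N',F'],[N,F])=z(N,N')\,\E_M[FF']$.
\end{lemma}

\begin{proof}
The space $W^1(M)$ is the orthogonal sum of $W^1_0(N)$, $W^1_0(N')$ and a copy
of $W^{1/2}(Y)$ with the form $D_N+D_{N'}$. So $\eta=\phi|_Y$ has law
$\mu_{D_N+D_{N'}}$, and $\E_M[FF'\mid\eta]=\E[F\mid\eta]\,\E[F'\mid\eta]$. Now
use \eqref{product}.
\end{proof}

If the double of $N$ is smooth, the lemma says that $[N,e^{-V_N}]$ is the square
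root of the projection to $Y$ of the Feynman--Kac measure of the double. This is
Pickrell's definition of the amplitude.

\subsection{Part 2. Boundedness}

Fix a cobordism $\Sigma$, a cap $N$ and a cocap $N'$. Put $M=N'\Sigma N$,
$\eta_i=\phi|_{Y_i}$, and
\[
D_0=D_N,\qquad D_0'=D_{N'\Sigma},\qquad D_1=D_{\Sigma N},\qquad D_1'=D_{N'}.
\]
The next lemma is a real form of Neretin's boundedness criterion for Gaussian
operators \cite{Ne}. The idea of testing against Gaussian vectors is taken from
there.

\begin{lemma}\label{free}
There is a constant $A$ such that, for all measurable $F,F'\ge0$,
\[
\E_M[F(\eta_0)F'(\eta_1)]\le A\,\|F\Omega_{D_0}\|\,\|F'\Omega_{D_1'}\| .
\]
\end{lemma}

\begin{proof}
On half-densities with values in $[0,\infty]$ define
\begin{align*}
T(F\Omega_{D_0})&=\Det(D_1+D_1')^{1/2}\,\E_M[F(\eta_0)\mid\eta_1]\,\Omega_{D_1},\\
T'(F'\Omega_{D_1'})&=\Det(D_0+D_0')^{1/2}\,\E_M[F'(\eta_1)\mid\eta_0]\,\Omega_{D_0'}.
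\end{align*}
By \eqref{product}, if $\xi=F\Omega_{D_0}$ and $\xi'=F'\Omega_{D_1'}$, then
$(\xi',T\xi)=\E_M[FF']=(T'\xi',\xi)$.

We claim that $T$ sends each $\Omega_Q$, $Q\in\cQ(Y_0)$, to a finite positive
multiple of some $\Omega_{Q'}$, $Q'\in\cQ(Y_1)$. Choose $\kappa\in(0,1]$ with
$Q\ge\kappa D_0$. Since $D_0(u|_{Y_0})\le\cE_N(u)$,
\[
\tilde\cE(u):=\cE_M(u)+(Q-D_0)(u|_{Y_0})\ge\kappa\,\cE_{\Sigma N}(u)+\cE_{N'}(u).
\]
So $\tilde\cE$ is a positive form and a trace class perturbation of $\cE_M$. By
(G2) and (G3), the image of $e^{-\frac12(Q-D_0)(\eta_0)}\gamma_M$ under $\eta_1$
is a multiple of a Gaussian $\mu_R$, where $R-D_1-D_1'$ is trace class and
$R\ge\kappa D_1+D_1'$. Thus $Q'=R-D_1'$ lies in $\cQ(Y_1)$, and
$\E_M[e^{-\frac12(Q-D_0)(\eta_0)}\mid\eta_1]$ is a multiple of
$e^{-\frac12(Q'-D_1)(\eta_1)}$. This proves the claim. The same argument applies
to $T'$.

Consequently $\Psi_j=(T'T)^j\Omega_{D_0}$ has the form $c_j\Omega_{Q_j}$, with
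$Q_j\in\cQ(Y_0)$. Put $a_j=(\Psi_0,\Psi_j)$, so that $(\Psi_i,\Psi_j)=a_{i+j}$.
Regard forms as operators by means of a fixed inner product on $W^{1/2}(Y_0)$.
By \eqref{product}, and because $Q_1+Q_j\ge Q_1$,
\[
\frac{a_{j+1}}{a_j}=\frac{(\Psi_1,\Psi_j)}{(\Psi_0,\Psi_j)}
=c_1\det\big(1+(Q_1+Q_j)^{-1}(Q_0-Q_1)\big)^{1/2}
\le c_1e^{\frac12\|Q_1^{-1}\|\,\|Q_0-Q_1\|_1}=:\beta .
\]
The bound $\beta$ is independent of $j$. Hence $\|\Psi_j\|^2=a_{2j}\le
\beta^{2j}a_0$, and $\Psi=\sum_j(2\beta)^{-j}\Psi_j$ converges in $\cH(Y_0)$. It
is strictly positive, and $T'T\Psi\le2\beta\Psi$. So $\Psi'=T\Psi$ is also
square integrable and strictly positive.

We finish with Schur's test. The pairing $(f'\Psi',T(f\Psi))$ is the integral of
$f(\eta_0)f'(\eta_1)$ against a positive measure. By the Schwarz inequality,
\[
(f'\Psi',T(f\Psi))^2\le(T'\Psi',f^2\Psi)\,(f'^2\Psi',T\Psi)
\le2\beta\,\|f\Psi\|^2\|f'\Psi'\|^2.\qedhere
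\]
\end{proof}

\begin{proposition}\label{closed}
For each cobordism there is a unique bounded operator $\cZ(\Sigma)$ satisfying
\eqref{defZ}. It is nonzero and preserves positivity. On cobordisms, $\cZ$
respects identities, vertical composition, adjoints and disjoint unions.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{sew} to the cuts $Y_1$ and $Y_0$ of $M$. For every cap and
cocap, and all $F\in\cO(N)$, $F'\in\cO(N')$, we get
\begin{equation}\label{twocuts}
\begin{split}
\big([N',F'],[\Sigma N,Fe^{-V_\Sigma}]\big)
&=\dz(L_M)^{-1/2}\,\E_M[FF'e^{-V_\Sigma}]\\
&=\big([N'\Sigma,F'e^{-V_\Sigma}],[N,F]\big).
\end{split}
\end{equation}
Fix $N$ and $N'$, and let $F$ and $F'$ be bounded functions of $\eta_0$ and
$\eta_1$. Condition on the field outside the open region between $Y_0$ and
$Y_1$. Theorem~\ref{nelson} and Lemma~\ref{free} give
\[
|\E_M[FF'e^{-V_\Sigma}]|\le A\,\E_M|FF'|\le A\,\|[N,F]\|\,\|[N',F']\| .
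\]
So there is a bounded operator $\cZ(\Sigma)$ such that \eqref{defZ} holds for
these $F$. Its transpose satisfies
\begin{equation}\label{transpose}
\cZ(\Sigma)^t[N',F']=[N'\Sigma,F'e^{-V_\Sigma}]
\end{equation}
for these $F'$. Now keep $N'$ and these $F'$, and use \eqref{twocuts} with an
arbitrary cap and an arbitrary $F$. This gives \eqref{defZ} in general, and
\eqref{transpose} follows in general in the same way.

By \eqref{defZ} the operator is real, nonzero and positivity preserving. So
\eqref{transpose} says that $\cZ(\Sigma^*)=\cZ(\Sigma)^*$. If $N$ is a cap for
$\Sigma_1$, then $\Sigma_1N$ is a cap for $\Sigma_2$, and
$V_{\Sigma_2\circ\Sigma_1}=V_{\Sigma_1}+V_{\Sigma_2}$. This gives the
composition law. The statements on identities and disjoint unions are immediate
from \eqref{defZ}.
\end{proof}

\subsection{Part 3. The thin part of a cobordism}

The \emph{thin part} of $\Sigma$ is
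$Y_0\setminus\supp\Sigma=Y_1\setminus\supp\Sigma$.

\begin{lemma}\label{weyl}
$\cZ(\Sigma)$ intertwines the Weyl operators in the thin part.
\end{lemma}

\begin{proof}
For multiplication operators this follows from \eqref{defZ}, because $\eta_0$
and $\eta_1$ agree on the thin part. For translations, let $u\in W^1(N)$ have
boundary value $g$. Then
\[
\tau_g[N,F]=\big[N,\;F(\phi-u)\,e^{\cE_N(\phi,u)-\frac12\cE_N(u)}\big].
\]
To see this, write $u=u_0+\Pi_Ng$. Apply (G4) to the translation of the
Dirichlet field by $u_0$, and use
$\tau_g\Omega_{D_N}=e^{D_N(\eta,g)-\frac12D_N(g)}\Omega_{D_N}$.

If $g$ is compactly supported in the thin part, choose $u$ vanishing near
$\supp\Sigma$, and extend it by zero to $\Sigma N$. The exponential factor is
then the same for $N$ and for $\Sigma N$, and
$V_\Sigma(\phi-u)=V_\Sigma(\phi)$. Now use \eqref{defZ}.
\end{proof}

\begin{lemma}\label{germ}
$\cZ(\Sigma)$ is unchanged if the germ of the surface is modified along the thin
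part, keeping the arclength of the curves and the germ along $\supp\Sigma$.
\end{lemma}

\begin{proof}
Let $N$ be a compact surface with boundary $Y_0$ which agrees with the past side
of the germ near $\supp\Sigma$, but perhaps not elsewhere. Then $\Sigma N$ is
still smooth, and it is unaffected by the modification. So it suffices to prove
\eqref{defZ} for such $N$. Let $N'$ be a cocap. By \eqref{transpose}, and
Lemma~\ref{sew} for the Lipschitz surface $M=N'\Sigma N$, this reduces to
\begin{equation}\label{zz}
z(\Sigma N,N')=z(N,N'\Sigma).
\end{equation}

In boundary normal coordinates the metric of $N$ is $dr^2+w(x,r)^2dx^2$. The
surface $M$ is smooth if the Taylor series of $w$ at $r=0$ is the one prescribed
by the germ. Multiplying the metric by $e^{2a(x)r^j}$, $j\ge1$, adds $a$ to the
$j$th Taylor coefficient and leaves the lower ones alone. By induction and
Borel's lemma there is $\sigma\in C^\infty(N)$, vanishing on $Y_0$ and near
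$\supp\Sigma$, such that multiplying the metric of $N$ by $e^{2\sigma}$ makes
$M$ smooth.

Multiply the metric of $N$ by $e^{2s\sigma}$, $0\le s\le1$. At $s=1$,
\eqref{zz} holds by \eqref{BFK}. We show that the ratio of its two sides is
independent of $s$. A dot denotes $d/ds$, and all quantities refer to the metric
with parameter $s$.

Let $p_t^N$ and $p_t^{\Sigma N}$ be the Dirichlet heat kernels of $\Delta$, and
put
\[
k(t)=\int_N\sigma(x)\,(p_t^{\Sigma N}-p_t^N)(x,x)\,dA .
\]
The support of $\sigma$ has positive distance from $\supp\Sigma$. So
$k(t)=O(e^{-c/t})$ as $t\downarrow0$, uniformly in $s$. Since
$\dot\Delta=-2\sigma\Delta$, we have $\frac d{ds}\tr
e^{-t\Delta}=-2t\frac d{dt}\tr(\sigma e^{-t\Delta})$. Integrating by parts, the
difference of the zeta functions of $L_{\Sigma N}$ and $L_N$, at a point
$\nu$ with large real part, has $s$-derivative
\[
\frac2{\Gamma(\nu)}\int_0^\infty\frac{d}{dt}\big(t^\nu e^{-m^2t}\big)\,k(t)\,dt .
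\]
This is entire in $\nu$, with bounds uniform in $s$. Differentiating at $\nu=0$
gives
\begin{equation}\label{var1}
\frac d{ds}\log\frac{\dz L_{\Sigma N}}{\dz L_N}
=2m^2\int_0^\infty e^{-m^2t}k(t)\,dt
=2m^2\int_N\sigma\,(G_{\Sigma N}-G_N)(x,x)\,dA,
\end{equation}
where $G_N$ and $G_{\Sigma N}$ are the Dirichlet Green functions.

The Dirichlet integral is conformally invariant, so $D_N$ varies only through
the mass term. Green's formula gives
$D_N(s')-D_N(s)=m^2\Pi_N(s')^*(e^{2(s'-s)\sigma}-1)\Pi_N(s)$. The operator
$\Pi_N(s):W^{1/2}(Y_0)\to L^2(N)$ is Hilbert--Schmidt, being bounded on
$W^{-1/2}(Y_0)$. It is continuous in $s$ for that norm, by the resolvent
identity. So $D_N$ is differentiable in trace norm, with $\dot
D_N(\eta)=2m^2\int\sigma(\Pi_N\eta)^2dA$. The same holds for $D_{\Sigma N}$.
With $h_0=\Pi_N\eta_0$ and $h_1=\Pi_{\Sigma N}\eta_1$, and the notation of Part
2, we obtain
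\[
\frac d{ds}\log\Det(D_i+D_i')=\tr\big((D_i+D_i')^{-1}\dot D_i\big)
=2m^2\int_N\sigma\,\E_M[h_i(x)^2]\,dA .
\]
In the interior of $N$, the covariance of $\gamma_M$ equals both
$G_N(x,y)+\E_M[h_0(x)h_0(y)]$ and $G_{\Sigma N}(x,y)+\E_M[h_1(x)h_1(y)]$.
Therefore
\[
\frac d{ds}\log\frac{\Det(D_1+D_1')}{\Det(D_0+D_0')}
=-2m^2\int_N\sigma\,(G_{\Sigma N}-G_N)(x,x)\,dA .
\]
This cancels \eqref{var1}. The surfaces $N'$ and $N'\Sigma$ do not vary, so
\eqref{zz} follows.
\end{proof}

\subsection{Part 4. From closed curves to intervals}

Let $\Sigma:I_0\Rightarrow I_1$ be any $2$-morphism. Arcs of length zero do not
meet its support, and we discard them for the moment. A \emph{closure} is a
compact oriented piece $K$ such that $I_0\cup K$ is closed and oriented.
Continue the germ along $K$ in any way. This gives a cobordism $\Sigma\cup K$
with the same support, and by Lemma~\ref{germ} its operator does not depend on
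the continuation.

Let $X_i$ be $I_i$ with a thin collar removed. By Lemmas~\ref{weyl}
and~\ref{local}(d), $\cZ(\Sigma\cup K)$ is the extension of a unique
$t^K\in\cL(X_0,X_1)$. This operator is nonzero and preserves positivity.

\begin{proposition}\label{indep}
$t^K$ does not depend on $K$.
\end{proposition}

\begin{proof}
Let $K_0$ and $K_1$ be two closures. There is a $2$-morphism
$\Lambda:K_0\Rightarrow K_1$, for suitable germs along the $K_j$. To construct
it, use near each end a planar region $\{0\le x\le2\epsilon,\ 0\le y\le f(x)\}$,
where $f\ge0$ is smooth and vanishes exactly for $x\le\epsilon$. The sides
$x=2\epsilon$ and the remaining parts of $K_0$ and $K_1$ form finitely many
oriented closed curves. Fill them with discs, and extend the metric so that it
induces the given arclength on $K_0$ and $K_1$.

By Lemma~\ref{germ} we may assume that the germ of $\Sigma$ at each end is that
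of a Euclidean half-plane. Then $\Lambda$ can be joined both to $\Sigma$ and to
$\Sigma^*$. Let $X_j'$ be $K_j$ with a thin collar removed. Each $I_i$ is a
closure for $\Lambda$, and so gives a nonzero operator $s^i\in\cL(X_0',X_1')$.
By Lemma~\ref{germ}, the same $s^i$ is obtained from $I_i$ and from $I_i^*$.

The cobordism $\Sigma\cup\Lambda$ factors in two ways:
\[
(I_1\cup\Lambda)\circ(\Sigma\cup K_0)=(\Sigma\cup K_1)\circ(I_0\cup\Lambda).
\]
The pieces $X_i$ and $X_j'$ are disjoint. So by Proposition~\ref{closed} and
Lemma~\ref{local}(a), the operator of each side is the extension of a tensor
product. Extension is injective, and we get the first of the identities
\[
t^{K_0}\otimes s^1=t^{K_1}\otimes s^0,\qquad
(t^{K_0})^*\otimes s^0=(t^{K_1})^*\otimes s^1 .
\]
The second comes in the same way from $\Sigma^*\cup\Lambda$. The first identity
implies that $t^{K_1}=\kappa t^{K_0}$ and $s^1=\kappa s^0$ for a scalar
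$\kappa$, and $\kappa>0$ because the operators preserve positivity. The second
then gives $\kappa^2=1$.
\end{proof}

Denote this operator by $t(\Sigma)$. We define
$\cZ(\Sigma):\cM(I_0)\to\cM(I_1)$ to be its extension from $X_i$ to $\tilde
I_i$. By Lemma~\ref{local} this does not depend on the collar removed, and it is
a bounded bimodule map. For a cobordism we may take $K=\emptyset$, so the
definition agrees with the earlier one.

We now check Definition~\ref{ext}. Condition 1 is part of
Proposition~\ref{fusion}. Conditions 2 and 4, and condition 5 for $\cZ$, are
identities between local operators. They hold after extension to closures, by
Proposition~\ref{closed}, and hence they hold.

For condition 3, let $J$ be a $1$-morphism which can be joined to $\Sigma$ on
the right, along $B$. If $K$ is a closure for $\Sigma\cup J$, then $J\cup K$ is
a closure for $\Sigma$. By Proposition~\ref{indep}, $\cZ(\Sigma\cup J)$ is
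therefore an extension of $t(\Sigma)$. Write $\tilde I_i=\tilde X_i\cup B_+$.
For $t$ as in \eqref{Phi} and $\zeta\in\cM(I_0)$, Lemma~\ref{local}(b) gives
\[
\Phi\big(\cZ(\Sigma)\zeta\boxtimes t_{B_-}\big)=t_{\tilde X_1}\cZ(\Sigma)\zeta
=\cZ(\Sigma\cup J)\,t_{\tilde X_0}\zeta
=\cZ(\Sigma\cup J)\,\Phi(\zeta\boxtimes t_{B_-}).
\]
This is condition 3 when the second factor is an identity. The case in which the
first factor is an identity is symmetric. For $\Sigma':J_0\Rightarrow J_1$ we
have $\Sigma\cup\Sigma'=(\Sigma\cup J_1)\circ(I_0\cup\Sigma')$, so the general
case follows from condition 2. This proves (a).

\subsection{Part 5. Traces and subdivision}

Let $\Sigma$ be thick. Apply Lemma~\ref{sew} to the decomposition of $N'\Sigma
N$ into $\Sigma$ and $N\sqcup N'$, and compare with \eqref{twocuts}. This shows
that $\cZ(\Sigma)$ has kernel $[\Sigma,e^{-V_\Sigma}]$, so it is
Hilbert--Schmidt. Cutting along a curve parallel to $Y_0$ writes
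$\Sigma=\Sigma_2\circ\Sigma_1$ with both factors thick, so $\cZ(\Sigma)$ is
trace class. If $Y_0=Y_1$, its trace is the pairing of the kernels of
$\cZ(\Sigma_1)$ and $\cZ(\Sigma_2)$, which Lemma~\ref{sew} evaluates. This
proves (b).

For (c), write the two slices as $N_i=\{f_i\ge0\}$, with $0$ a regular value of
$f_i$. Partial sums of a partition of unity give smooth functions $0=s_0\le
s_1\le\dots\le s_l\le1$ such that $s_l=1$ near the support and each
$s_j-s_{j-1}$ is supported in a member of the cover. For $\kappa>0$ put
\[
F_j=(1-s_j)f_0+\kappa s_jf_1,\qquad N^j=\{F_j\ge0\}.
\]
Then $N_0=N^0\subset N^1\subset\dots\subset N^l=N_1$, and $N^j$ differs from
$N^{j-1}$ only where $s_j\ne s_{j-1}$. It remains to make $0$ a regular value of
each $F_j$. There are three kinds of zeros.

If $f_0=f_1=0$, then $df_0$ and $df_1$ are positive multiples of each other, so
$dF_j\ne0$. If exactly one of $f_0,f_1$ vanishes, then $s_j$ is $0$ or $1$.
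Hence $ds_j=0$, and $dF_j$ is $df_0$ or $\kappa\,df_1$. Otherwise $f_0<0<f_1$
and $0<s_j<1$. Such a zero is regular if $\kappa$ is a regular value of
$-(1-s_j)f_0/(s_jf_1)$, and by Sard's theorem this holds for almost every
$\kappa$. The proof of Theorem~\ref{main} is complete.

\begin{remark}
The interaction entered only through its additivity, its locality, and
Theorem~\ref{nelson}. The last is trivial if $V\ge0$. So Theorem~\ref{main} also
holds for the interactions ${:}e^{a\phi}{:}$ and ${:}\cosh a\phi{:}$ with
$a^2<4\pi$.
\end{remark}

\subsection{Corners}

One might hope to cut along piecewise smooth curves, such as the edges of a
geodesic triangulation. This cannot be done with half-densities.

\begin{proposition}
Let a piecewise smooth closed $1$-manifold $Y$ cut a closed surface into $N$ and
$N'$. Suppose that all angles of $N$ lie in $(0,2\pi)$, and that one of them is
$\alpha\ne\pi$. Then $\mu_{2D_N}$ and $\mu_{2D_{N'}}$ are mutually singular.
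\end{proposition}

\begin{proof}
Near the corner choose coordinates in which the two sides are rays, parametrized
by arclength $r$, and the metric is Euclidean at the vertex. Fix a nonzero $v\in
C_c^\infty(\R)$, and put $\eta_j=v(j+\log r)$ on both rays. In logarithmic polar
coordinates, translated by $j$, the sector $N$ exhausts the strip
$\R\times[0,\alpha]$ as $j\to\infty$. On compact sets the conformal structure
tends to the flat one, and the mass term tends to $0$.

It follows that $D_N(\eta_j)$ tends to the least Dirichlet integral on the strip
with boundary value $v$ on both sides. The upper bound comes from compactly
supported extensions, and the lower bound from weak lower semicontinuity on
compact sets. By Fourier transformation this least value is
\[
e(\alpha)=\frac1\pi\int k\tanh(k\alpha/2)\,|\hat v(k)|^2dk .
\]
Similarly $D_{N'}(\eta_j)\to e(2\pi-\alpha)$, which differs from $e(\alpha)$.
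The $\eta_j$ are bounded in $W^{1/2}(Y)$ and tend to $0$ in $L^2$, so they tend
to $0$ weakly. Hence $D_N-D_{N'}$ is not compact, and (G1) applies.
\end{proof}

The amplitudes of $N$ and $N'$ would be functions times $\mu_{2D_N}^{1/2}$ and
$\mu_{2D_{N'}}^{1/2}$, so their pairing would vanish for every normalization.
For the massless field on the circle, the exact condition for this kind of
equivalence is that the welding homeomorphism be Weil--Petersson \cite{FS}.

\section{Appendix A: Conditional Half-Densities}

Let $\cC$ be a measure class on a standard Borel space $S$. Its Hilbert space of
half-densities $\cH(\cC)$ consists of the expressions $f\nu^{1/2}$, where
$\nu\in\cC$ and $f\in L^2(\nu)$, with $f\nu^{1/2}$ identified with
$f\,(d\nu/d\nu')^{1/2}\nu'^{1/2}$. The product of two half-densities is a finite
measure, and their bilinear pairing is its total mass. See \cite[Appendix A]{Pi}.

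Let $\pi:S\to S_0$ be a Borel map to another standard Borel space, and let
$\cC_0$ be the image class. Disintegrate a probability measure $\nu\in\cC$ as
$\int\nu^\eta d\nu_0(\eta)$. If $\nu$ is multiplied by a positive density
$\rho$, then $\nu_0$ is multiplied by $\E[\rho\mid\eta]$ and $\nu^\eta$ by
$\rho/\E[\rho\mid\eta]$. This observation, and the uniqueness of
disintegrations, give the facts used in Section~\ref{hilbert}.

(1) The class $\cC^\eta$ of $\nu^\eta$ is independent of $\nu$ for a.e.\ $\eta$.
We call it the conditional class. The identification
\[
\cH(\cC)=\int^\oplus_{\cC_0}\cH(\cC^\eta),\qquad
f\nu^{1/2}\longmapsto\big(f\,(\nu^\eta)^{1/2}\big)_\eta\;\nu_0^{1/2},
\]
is also independent of $\nu$.

(2) For a composite $S\to S_1\to S_0$, performing this identification in two
stages gives the same result as performing it in one.

(3) Let two classes lie over $\cC_0$. A bounded operator between their spaces of
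half-densities intertwines $L^\infty(\cC_0)$ if and only if it is given by an
essentially bounded measurable family of operators between the fibers
\cite[Part II]{D}. Its norm is the essential supremum of their norms. It
preserves positivity if and only if almost all of them do.

(4) Let $S=S_1\times_{S_0}S_2$, and let $\cC_i$ be the image of $\cC$ on $S_i$.
Suppose that $\cC$ contains a measure for which the two factors are
conditionally independent over $S_0$. Then $\cC^\eta$ is the product of
$\cC_1^\eta$ and $\cC_2^\eta$. The conditional class given a point of $S_2$
lying over $\eta$ is $\cC_1^\eta$. This applies in Lemma~\ref{markov}(b),
because $\cD'(X^\circ)$ is the fiber product of $\cD'(X_1^\circ)$ and
$\cD'(X_2^\circ)$ over $\cD'(C^\circ)$.

\end{document}
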